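# Data Assimilation of Fluid Flow Is Computationally Hard, Even When the Data Determine the Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nudging, with or without a reduced order model, recovers a Navier–Stokes flow from observations on a sufficiently fine mesh. Coarser observations may still determine the flow, and one may hope that a better algorithm then recovers it. We prove that, under standard complexity assumptions, no efficient algorithm does so in general. For any observation mesh and any small noise level, we construct one smooth force, periodic in space and time, for the 2D Navier–Stokes equations in a no-slip channel. For this force there are observation records that determine the flow up to an exponentially decaying error. Unless NP = RP, no polynomial time algorithm recovers the flow from such records, even if a large error is allowed. The viscosity, force, and mesh stay fixed as the channel grows longer, and nudging on a mesh finer by a constant factor recovers the same flows. For the same force, with finitely many sensors and Gaussian noise, the optimal filter is accurate while no efficient filter is, provided one-way permutations exist.

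**Keywords:** Navier–Stokes equations, data assimilation, reduced order modeling, computational complexity.

## 1. Introduction

*Data assimilation (DA)* estimates a flow from its governing equations and partial observations. Two questions arise: whether the observations determine the flow, and whether the flow can be computed from them at a reasonable cost. For the *Navier–Stokes equations (NSE)*, these have been studied along several lines.

*(i) Determining data:* Finitely many sufficiently dense observations determine the long time behavior of a 2D flow [7]. Delay embedding theorems show that far fewer can suffice if their history is used [20].

*(ii) Nudging:* Azouani, Olson, and Titi [3] add a feedback term $\mu I_H(v-u_{obs})$ to the equations, where $I_H$ interpolates on a mesh of size $H$. The estimate $v$ converges to the true flow if $\mu$ is large enough and
$$\mu H^2\lesssim\nu. \tag{1.1}$$
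Computations succeed on much coarser meshes than the theory requires [9]. The relation between (i) and (ii) is examined in [5].

*(iii) Reduced order models:* Zerfas, Rebholz, Schneier, and Iliescu [23] nudge a *reduced order model (ROM)* and obtain long time accuracy at low cost; see also [8]. Their analysis again needs a condition of type (1.1).

*(iv) Variational and Bayesian methods:* These aim to use all the information in the data, and practical versions replace the exact problem by an approximation [16].

This leaves open whether some efficient algorithm succeeds *whenever the data determine the flow*. We answer this negatively for the 2D NSE in a no-slip channel, in two settings.

- With sensors on an arbitrary fixed mesh and arbitrarily small bounded noise, recovery is NP-hard under randomized reductions, even from records that determine the flow (Theorem 5.2). Nudging on a mesh finer by a constant factor succeeds on the same flows. In this sense, (1.1) is optimal up to a constant among all efficient algorithms.
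- With a fixed finite set of sensors, Gaussian noise, and random initial data, the optimal filter is accurate, but an accurate efficient filter would invert one-way permutations (Theorem 5.5).

Our problem differs from secure state estimation, which is NP-hard because an adversary may corrupt an unknown subset of the sensors [17]. Here every sensor is accurate. It also differs from the constructions of Turing complete flows in [4, 19], which concern the forward problem in three dimensions. For an inverse problem, the computation must be stable in the space of velocity fields, and its details must remain hidden from the sensors. The data must also exclude all competing flows.

The proof makes the fluid run a cellular automaton whose state is only partly visible. It draws on several known ideas:

- large, fast controls [1, 10] and the control of ensembles [2];
- action at a distance through the pressure, also used in [13], and Kato's boundary corrector [14];
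- direct insertion of data [12] and exponential weights [6];
- simulation of automata by specially designed PDEs [18], and reductions from cryptography to inference [15].

Section 2 fixes the setting. Section 3 shows that a force chosen in advance can imitate any finite-rank feedback. Section 4 uses this to run automata stably in channels of any length. Section 5 proves the two theorems, and Section 6 lists what remains open.

## 2. Notation and Preliminaries

Let $\Omega=\mathbb R\times(0,\pi)$ and $Q_j=(j,j+1)\times(0,\pi)$. After rescaling we may take $\nu=1$, so the NSE read
$$u_t+u\cdot\nabla u+\nabla p-\Delta u=f,\qquad \nabla\cdot u=0,\qquad u|_{\partial\Omega}=0,\qquad \int_0^\pi u_1\,dy=0. \tag{2.1}$$
Solutions either have finite energy, or are periodic in $x$ together with $\nabla p$. In both cases $u=\nabla^\perp\psi=(-\psi_y,\psi_x)$, with $\psi=\psi_y=0$ on the walls. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product. Poincaré's inequality gives $\|\psi\|\le\|u\|\le\|\nabla u\|$ on every section of the channel.

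Let $\mathcal V=\nabla^\perp C_c^\infty(\Omega)$, with closures $\mathcal H$ in $L^2$ and $V$ in $H^1$, and let $\mathcal H_m=\mathcal H\cap H^m$. The Leray projector is $\mathbb P=\nabla^\perp\Delta^{-1}\operatorname{curl}$, with the Dirichlet Laplacian. Put
$$A=-\mathbb P\Delta,\qquad B(u,v)=\mathbb P(u\cdot\nabla v),\qquad b(u,v,w)=(u\cdot\nabla v,w).$$
Translation by $m$ in $x$ is denoted $T_m$, and $(p\otimes q)w=(w,q)p$. The *lift* of a $C^1$ map $\mathcal F$ is $\widehat{\mathcal F}(w,\zeta)=(\mathcal F(w),D\mathcal F(w)\zeta)$.

We use the following facts, which follow from the usual 2D energy estimates [21].

- $|b(w,v,w)|\le C\|\nabla v\|\|w\|\|\nabla w\|$.
- The solution map $S_f(t)$ is $C^1$ on $\mathcal H$. Its lift is Lipschitz on bounded sets, and for $t>0$ it maps them to bounded subsets of $V\times V$.
- Solutions starting in $V$ stay bounded in $V$ on finite time intervals. All these bounds depend on $f$ only through its space-time $L^2$ norm.
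- If $z_t+Az=\mathbb Ph$, then
$$\sup_t\|z\|_{H^1}^2+\int\big(\|z_t\|^2+\|z\|_{H^2}^2\big)dt\le C\Big(\|z(0)\|_{H^1}^2+\int\|h\|^2dt\Big). \tag{2.2}$$

The next lemma shows that distant parts of the channel interact weakly.

**Lemma 2.1.** *There is $\kappa>0$ with the following property. Let $z$, the sum of a periodic field and a finite energy field, be a strong solution on $[0,t_1]$ of*
$$z_t-\Delta z+\nabla p+a\cdot\nabla z+z\cdot\nabla a'=h$$
*with the side conditions in (2.1). Suppose that $a(t)$ and $a'(t)$ are bounded by $M$ in every $H^1(Q_j)$. Then for $\rho=1/\cosh\kappa(x-x_0)$,*
$$\sup_t\|\rho z\|_{H^1}+\|\rho z\|_{L^2_tH^2}\le C(M,t_1)\big(\|\rho z(0)\|_{H^1}+\|\rho h\|_{L^2_tL^2}\big).$$
*If $z$ has finite energy, this also holds with $\rho=1$.*

*Proof.* Write $z=\nabla^\perp\psi$ and $\tilde h=h-a\cdot\nabla z-z\cdot\nabla a'$. Then
$$(\partial_t\Delta-\Delta^2)(\rho\psi)=\rho\operatorname{curl}\tilde h+[\Delta,\rho]\psi_t-[\Delta^2,\rho]\psi .$$
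Since $|\rho^{(i)}|\le C\kappa^i\rho$, the right side has $H^{-1}$ norm at most $C\|\rho\tilde h\|+C\kappa(\|\rho z_t\|+\|\rho z\|_{H^2})$. It is therefore the curl of an $L^2$ field of that size. Apply (2.2) to $\nabla^\perp(\rho\psi)$, and absorb the terms containing $\kappa$ by taking $\kappa$ small.

The Ladyzhenskaya and Agmon inequalities on each $Q_j$ give
$$\|\rho(\tilde h-h)\|^2\le CM^2\|\rho z\|_{H^1}\|\rho z\|_{H^2}.$$
Young's and Gronwall's inequalities finish the proof. ∎

### 2.1. Data assimilation preliminaries

The observation operator $I_H$ acts on every $L^2(Q_j)^2$ as the same finite-rank operator, with norm at most $C_I$. We assume only that it does not vanish on $\mathcal V$. An example is the $L^2$ projection onto piecewise constants on a mesh of any size $H$.

Our force will have an integer period $D$ in $x$ and a period $P$ in $t$. The channel will have length $nD$, meaning that flows are $nD$-periodic. We use the following norms.

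- $\|w\|_D$ and $\|w\|_{1,D}$ are the suprema of the $L^2$ and $H^1$ norms over the *windows* $(j,j+D)\times(0,\pi)$, $j\in\mathbb Z$.
- $[\![w]\!]$ is the supremum of the space-time $L^2$ norm over all windows and all time intervals of length at most 1.
- $\|w\|_{\rm rms}=n^{-1/2}\|w\|_{L^2((0,nD)\times(0,\pi))}$, so that $\|w\|_{\rm rms}\le\|w\|_D$.

A *record* is a function $Y$ on $[0,T]$, with $T\in P\mathbb N$, whose values are $nD$-periodic fields in the range of $I_H$. It is piecewise constant in time, with jumps at rational multiples of $P$, and has rational coordinates in a fixed basis on each $Q_j$. A record is thus a finite input.

Fix a noise level $\varepsilon$ and a bound $\Theta$ on the initial state. An $nD$-periodic solution of (2.1) is *compatible* with $Y$ if
$$\|u(0)\|_{1,D}\le\Theta\qquad\text{and}\qquad [\![I_Hu-Y]\!]\le\varepsilon\ \text{ on }[0,T].$$
The record is *determining* if a compatible flow exists and any two compatible flows satisfy
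$$\|u(t)-u'(t)\|_D\le\varepsilon\,2^{-(t-T)/P}\qquad\text{for all }t\ge T. \tag{2.3}$$
Algorithms return fields in any form from which $L^2$ distances can be computed efficiently, for example as piecewise polynomials with rational data.

### 2.2. Complexity preliminaries

We use two published results.

**Lemma 2.2** (Valiant–Vazirani [22]). *Suppose a randomized polynomial time algorithm finds, with probability at least $2/3$, the satisfying assignment of every Boolean formula that has exactly one. Then NP = RP.*

**Lemma 2.3** (Goldreich–Levin [11]). *Suppose there are one-way permutations secure against circuits of polynomial size. Then, for even $k$, there are a permutation $\mathsf C$ of $\{0,1\}^k$ and a bit $\mathsf b(\mathbf z)$, both computable in polynomial time, with the following property. For uniformly random $\mathbf z$, no polynomial size family of randomized circuits computes $\mathsf b(\mathbf z)$ from $\mathsf C(\mathbf z)$ with probability at least $0.6$ for infinitely many $k$.*

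## 3. Feedback Without Measurements

All flows in this section have finite energy. A set $\mathcal B\subset\mathcal H\times\mathcal H$ is *tame* if, for every $\eta>0$, it lies within $\eta$ of a bounded subset of $V\times V$. Applying $e^{-tA}$ shows that it then lies within $\eta$ of a bounded subset of $\mathcal H_2\times\mathcal H_2$ as well. Tame sets need not be compact.

A *pulse* of duration $\tau$ is a force $f\in C_c^\infty((0,\tau)\times\Omega)^2$.

**Definition 3.1.** Let $\mathcal F:\mathcal H\to\mathcal H$ be $C^1$, with a lift that is uniformly continuous on bounded sets. We call $\mathcal F$ *realizable* if, for every tame $\mathcal B$ and every $\eta>0$, some pulse of duration $\tau<\eta$ satisfies
$$\sup_{\mathcal B}\|\widehat{S_f(\tau)}-\widehat{\mathcal F}\|<\eta,\qquad \int_0^\tau\|S_f(t)w-S_f(t)w'\|^2dt<\eta \tag{3.1}$$
for all first components $w,w'$ of elements of $\mathcal B$.

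The second condition will keep the sensors from learning the state during a pulse.

Compositions of realizable maps are realizable. Indeed, choose the first pulse, note that the image of $\mathcal B$ is bounded in $V\times V$, and choose the second pulse for this image. Within the class of maps in the definition, realizability also passes to limits whose lifts converge uniformly on tame sets.

For $a\in\mathcal V$, define the linearized Euler operator
$$L_aw=-\mathbb P(a\cdot\nabla w+w\cdot\nabla a)=-\mathbb P\big((\operatorname{curl}a)\,w^\perp+(\operatorname{curl}w)\,a^\perp\big).$$
It depends only on $w$ near $\operatorname{supp}a$, and $|(L_aw,w)|\le C\|w\|^2$. In vorticity form, $z'=L_az$ is a smooth transport equation plus a bounded perturbation, so it is well posed in $\mathcal H_2$. Hence $e^{sL_a}$ extends to a strongly continuous group on $\mathcal H$.

We begin by showing that viscosity and self-interaction are negligible on a fast time scale.

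**Lemma 3.2.** *For $0\le s\le1$, let*
$$\begin{aligned}
r'+\tau\big(Ar+B(r,r)\big)&=\alpha L_ar+g,\\
r_1'+\tau\big(Ar_1+B(r,r_1)+B(r_1,r)\big)&=\alpha L_ar_1+g_1+h .
\end{aligned}$$
*Suppose that the initial data lie in a tame set, $\alpha(s)$ is bounded, $g(s)$ and $g_1(s)$ are bounded in $\mathcal H_2$, and $h\to0$ in $L^2(0,1;\mathcal H)$ as $\tau\to0$. Let $(z,z_1)$ solve the same problem with $\tau=0$ and $h=0$. Then, uniformly as $\tau\to0$,*
$$\sup_s\big(\|r-z\|+\|r_1-z_1\|\big)\to0,\qquad \tau\int_0^1\|\nabla r\|^2ds\to0 .$$

*Proof.* Given $\eta$, change $z(0)$ by at most $\eta$ so that it is bounded in $\mathcal H_2$. The resulting solution and its $s$-derivative are bounded in $H^1$. Cut off its stream function in a thin layer along the walls, disjoint from $\operatorname{supp}a$. By Hardy's inequality, a layer of width $\omega$ changes both fields by $O(\omega^{1/2})$ in $L^2$. We obtain $Z(s)\in V$ with
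$$\|Z\|_{H^2}\le C_\eta,\qquad \|Z-z\|\le C\eta,\qquad \|Z'-\alpha L_aZ-g\|\le\eta .$$

For $d=r-Z$ we have $|b(r,r,d)|=|b(Z+d,Z,d)|\le C_\eta\|d\|(1+\|\nabla d\|)$. Testing with $d$ gives
$$(\|d\|^2)'+\tau\|\nabla d\|^2\le(C+\tau C_\eta)\|d\|^2+\eta^2+\tau C_\eta .$$
Letting $\tau\to0$ and then $\eta\to0$ proves the claims about $r$.

Construct $Z_1$ from $z_1$ in the same way, and let $d_1=r_1-Z_1$. The trilinear terms are now bounded by
$$C\|r\|\|Z_1\|_{L^\infty}\|\nabla d_1\|+C\|\nabla r\|\|d_1\|\|\nabla d_1\|.$$
So $d_1$ satisfies the same inequality as $d$, with the extra terms $C\tau\|\nabla r\|^2\|d_1\|^2+\|h\|^2$. Gronwall's inequality applies again. ∎

Take $\chi\in C_c^\infty(0,1)$ with integral 1, and $a,c\in\mathcal V$. Put
$$W=\tau^{-1}\chi(t/\tau)a,\qquad f=W_t-\Delta W+W\cdot\nabla W+\tau^{-1}\chi(t/\tau)c .$$
Then $r(s)=(u-W)(\tau s)$ satisfies Lemma 3.2 with $\alpha=\chi$ and $g=\chi c$. Differences of solutions stay bounded as $\tau\to0$. Therefore $e^{L_a}$ and the translation $w\mapsto w+c$ are realizable.

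**Lemma 3.3.** *For every compact linear operator $X$ on $\mathcal H$, the map $e^X$ is realizable.*

*Proof.* Let $\mathfrak g$ be the set of compact $X$ for which $e^{tX}$ is realizable for all real $t$. By the Lie–Trotter formulas for bounded operators, $\mathfrak g$ is a norm closed Lie algebra. The dual of the compact operators is the trace class. So by Mazur's theorem, $\mathfrak g$ contains every compact operator that is the weak operator limit of a bounded sequence in $\mathfrak g$.

*Step 1: disjoint supports.* Let $a,c\in\mathcal V$ have disjoint supports. Then $L_cw$ is harmonic near $\operatorname{supp}a$, with all derivatives there bounded by constant multiples of $\|w\|$. Hence $L_aL_c$ and $L_cL_a$ are compact. By compactness,
$$(e^{sL_a}-I)(e^{sL_c}-I)=\int_0^s\!\!\int_0^se^{tL_a}L_aL_ce^{t'L_c}\,dt\,dt'=s^2L_aL_c+o(s^2)$$
in operator norm. It follows that
$$e^{-sL_a}e^{-sL_c}e^{sL_a}e^{sL_c}=I+s^2[L_a,L_c]+o(s^2).$$
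Taking powers shows that $[L_a,L_c]\in\mathfrak g$.

*Step 2: distant supports.* Let $h_k^\pm=\nabla^\perp(e^{\pm kx}\sin ky)$ and $h^\pm=h_1^\pm$. The matrices $S^\pm=\nabla h^\pm$ are symmetric and traceless. Define
$$p_a^\pm=L_ah^\pm,\qquad q_a^\pm=2\,\mathbb P(S^\pm a).$$
Integration by parts gives $-(a\cdot\nabla w+w\cdot\nabla a,h^\pm)=(w,q_a^\pm)$.

The Green function of the strip is $-\sum_k(\pi k)^{-1}e^{-k|x-x'|}\sin ky\sin ky'$. Thus, to the left of a compactly supported $F$,
$$\mathbb PF=\sum_{k\ge1}(\pi k)^{-1}(F,h_k^-)\,h_k^+ ,$$
and to its right the superscripts are exchanged. Keeping the term $k=1$, we find as $m\to\infty$ that
$$X_m(a,c):=\pi e^m[L_a,L_{T_mc}]=p_a^+\otimes T_mq_c^--T_mp_c^-\otimes q_a^++O(e^{-m}).$$
Since $T_m\to0$ weakly, the weak limit of $-[X_m(a,c),X_m(a',c')]$ gives
$$\beta(c,c')\,p_a^+\otimes q_{a'}^+-\beta(c',c)\,p_{a'}^+\otimes q_a^+\in\mathfrak g,\qquad \beta(c,c'):=(q_c^-,p_{c'}^-). \tag{3.2}$$

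*Step 3: separating the two terms.* Write $h=h^-=-e^{-x}(\cos y,\sin y)$ and $S=S^-$. Since $h\cdot\nabla c'-Sc'\in\mathcal V$,
$$\beta(c,c')=-4(\mathbb PSc,\mathbb PSc')+2(Sc,Sc')-2(Sc,h\cdot\nabla c').$$
For $c'=c$, the last term equals $(c,(h\cdot\nabla S)c)$.

Fix $0\ne\vartheta\in C_c^\infty(\Omega)$, and take $c=N^{-1}\nabla^\perp(\vartheta\cos Nx)$ and $c'=N^{-1}\nabla^\perp(\vartheta\sin Nx)$. Up to $O(1/N)$, these fields are vertical, and $\mathbb P$ keeps only the vertical component of $Sc$. We have $S_{22}=h_1=-e^{-x}\cos y$, $S_{12}^2+S_{22}^2=e^{-2x}$, and $h\cdot\nabla S_{22}=-e^{-2x}$. Therefore, as $N\to\infty$,
$$\beta(c,c)\to\tfrac12\int\vartheta^2e^{-2x}(1-4\cos^2y),\qquad \frac{\beta(c,c')-\beta(c',c)}{N}\to-2\int\vartheta^2e^{-2x}\cos^2y .$$
So $\beta$ is neither antisymmetric nor symmetric. The span of the vectors $(\beta(c,c'),\beta(c',c))$ is invariant under exchange of coordinates, and hence equals $\mathbb R^2$.

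By (3.2), every $p_a^+\otimes q_{a'}^+$ lies in $\mathfrak g$. By reflection in $x$, so does every $p_a^-\otimes q_{a'}^-$.

*Step 4: density.* Suppose $\nabla^\perp\psi\in\mathcal H$ is orthogonal to all $p_a^+=-\mathbb P((\operatorname{curl}a)(h^+)^\perp)$. Then $e^xG$ is harmonic, where $G=\cos y\,\psi_x-\sin y\,\psi_y$. Take Fourier transforms in $x$. For almost every $\xi$ we have $\hat\psi\in H_0^1(0,\pi)$ and
$$\hat G=i\xi\cos y\,\hat\psi-\sin y\,\hat\psi',\qquad \hat G''+(1+i\xi)^2\hat G=0 .$$
Hardy's inequality gives $\hat G/\sin y\in L^2$, so $\hat G$ vanishes at both ends. For $\xi\ne0$ the number $(1+i\xi)^2$ is not real, and thus $\hat G=0$. Then $|\hat\psi|$ is constant in $y$, so $\psi=0$. Hence the $p_a^+$ are dense in $\mathcal H$, and by reflection so are the $p_a^-$.

Now suppose $\nabla^\perp\psi$ is orthogonal to all $q_a^+$ and $q_a^-$. Then $\operatorname{curl}(S^\pm\nabla^\perp\psi)=0$, that is,
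$$\cos y\,(\psi_{yy}-\psi_{xx})\pm2\sin y\,\psi_{xy}=0 .$$
So $\psi_{xy}=0$, which forces $\psi=0$.

It follows that $\mathfrak g$ contains all rank-one operators, and therefore all compact ones. ∎

We now use the quadratic term of the NSE to pass from linear to nonlinear maps.

**Proposition 3.4.** *Let $\Pi$ be the orthogonal projection onto a finite-dimensional space $E\subset\mathcal V$, and let $F:E\to E$ be smooth. Then the feedback map $w\mapsto w+F(\Pi w)$ is realizable.*

*Proof.* Choose $\xi,e\in\mathcal V\setminus\{0\}$ with disjoint supports and with $B_0:=B(\xi,\xi)\ne0$. Then $(B_0,e)=0$. We first realize
$$\mathcal Q(w)=w-(w,e)^2B_0 .$$

Fix a small $\omega>0$. Let $G$ multiply the component along $B_0$ by $\omega^2$ and leave its orthogonal complement fixed. Put $\gamma=\omega\tau^{-1/2}$. We apply, in order, the map $(I+\gamma\,\xi\otimes e)G$, unforced evolution for time $\tau$, and the map $G^{-1}(I-\gamma\,\xi\otimes e)$. Both linear maps are realizable by Lemma 3.3, since $(\xi\otimes e)^2=0$.

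Let $m=(w,e)$, and write the unforced solution as $\gamma m\xi+r(t/\tau)$. Then $r(0)=Gw$ and
$$r'+\tau\big(Ar+B(r,r)\big)=\tau\gamma m(L_\xi r-A\xi)-\omega^2m^2B_0 . \tag{3.3}$$
Since $\tau\gamma\to0$, Lemma 3.2 gives $r(1)\to Gw-\omega^2m^2B_0$ as $\tau\to0$. The right side of (3.3) is orthogonal to $e$, so $(r(1),e)=m+O(\tau)$. The final state is therefore $G^{-1}r(1)+O(\tau^{1/2})$, which tends to $\mathcal Q(w)$.

Differentiating (3.3) in a direction $\zeta$, with $m_1=(\zeta,e)$, gives the second equation of Lemma 3.2 with
$$g_1=-\tau\gamma m_1A\xi-2\omega^2mm_1B_0,\qquad h=\tau\gamma m_1L_\xi r .$$
Here $\int\|h\|^2\le C\tau\int\|\nabla r\|^2\to0$, and again $(r_1(1),e)=m_1+O(\tau)$. So the lifts converge too, uniformly on tame sets. The unforced stage contributes $O(\omega^2+\tau)$ to the integral in (3.1). Choosing $\omega$, then $\tau$, and then the two pulses shows that $\mathcal Q$ is realizable.

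Conjugating $\mathcal Q$ by rotations and dilations of finite-dimensional subspaces, we realize $w\mapsto w+(w,e')^2p$ for all $e'\perp p$. In orthonormal coordinates, polarization now lets us add to one coordinate any multiple of a product of two coordinates different from it. By Lemma 3.3, we can also add a multiple of another single coordinate.

By $C^1$ approximation on bounded sets, we may assume that $F$ is a polynomial. Choose enough auxiliary coordinates, orthogonal to $E$, in the spectral subspace $\{A\ge\eta^{-2}\}$. Their projection $\Pi'$ satisfies $\|\Pi'w\|\le\eta\|\nabla w\|$, and $I-\Pi'=\lim_{t\to\infty}e^{-t\Pi'}$ is realizable.

Now clear the auxiliary coordinates, compute the monomials of $F$ in them, add $F(\Pi w)$ to the component in $E$, and clear them again. This realizes $w\mapsto w+F(\Pi w)-\Pi'w$. Let $\eta\to0$. ∎

## 4. Stability Analysis

Fix a finite alphabet $\Sigma$ with at least two symbols, linearly independent *patterns* $\varphi_s\in\mathcal V$ for $s\in\Sigma$, and two maps $\gamma_\pm:\Sigma^2\to\Sigma^2$. Let $\Theta\ge1+2\max_s\|\varphi_s\|_{H^1}$ and
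$$\mathcal K=\{\lambda\varphi_s:\ 0\le\lambda\le1,\ s\in\Sigma\}.$$

Let $\{e_s\}$ be the dual basis in the span of the patterns. Take a smooth $\chi:\mathbb R\to[0,1]$ that vanishes on $(-\infty,0]$ and equals 1 on $[1/4,\infty)$. Define
$$\lambda_s(w)=\prod_{s'\ne s}\chi\big((w,e_s-e_{s'})\big),\qquad \Lambda(w)=\sum_s\lambda_s(w)\varphi_s .$$
At most one $\lambda_s(w)$ is nonzero, so $\Lambda(w)\in\mathcal K$. Also $\Lambda(0)=0$. There is $\delta_0\in(0,1)$ such that $\Lambda=\varphi_s$ near $w$ whenever the projection of $w$ onto the span of the patterns lies within $\delta_0$ of some $\lambda\varphi_s$ with $\lambda\in[1/2,1]$. Fix $0<\delta<\delta_0/10$.

### 4.1. Two registers

A *register* is a location that holds a pattern. Two registers at integer offset $d$ give the field
$$\Phi_d(s,s')=\varphi_s+T_d\varphi_{s'} .$$
Given an integer $R$, we allow the offsets $|d|\ge2R$ and two kinds of *moves*:

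- a *step* sends $\Phi_d(s,s')$ to $\Phi_{d\pm1}(s,s')$;
- an *exchange*, at $d=\pm2R$, sends it to $\Phi_d(\gamma_\pm(s,s'))$.

In either case we denote the result by $\Psi(s,s')$.

**Lemma 4.1.** *There is an integer $R$, with all patterns supported in $|x|<R$, such that each move has a force $f^0+T_df^1\in C_c^\infty((0,t_*)\times\Omega)^2$ with the properties below. Here $t_*\ge2$, and $(t_*,f^0,f^1)$ comes from a finite list independent of $d$. Let $v$ and $v^0$ be the solutions starting from $w$ and from $0$.*

*(a) If $\|w-\Phi_d(s,s')\|\le5\delta$, then*
$$\|v(t_*)-\Psi(s,s')\|\le\delta/4,\qquad \|\partial v(t_*)/\partial w\|_{\mathcal H\to\mathcal H}\le10^{-3},$$
*and $\|v-v^0-\Phi_d(s,s')\|_{L^2(I\times\Omega)}\le7\delta$ on every time interval $I$ of length at most 1.*

*(b) If $\|w\|\le5\Theta$, then either $\|v(t_*)-\Psi(s,s')\|\le\delta/4$ for some $s,s'$, or*
$$\|v-v^0-\Phi^0-T_d\Phi^1\|_{L^2((t_*-1,t_*)\times\Omega)}\le\delta$$
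*for some $\mathcal K$-valued functions $\Phi^0(t),\Phi^1(t)$, one of which takes values in $\frac12\mathcal K$.*

*Proof.* *Step 1: choice of modes.* Take $t_1$ large and then $\eta$ small. Let $C_0$ be a large absolute constant. There are $\eta'\in(0,\delta_0)$ and a finite-dimensional space $E\subset\mathcal V$ containing the patterns, with projection $\Pi$, such that
$$|b(r,\varphi,r)|+|(\Delta\varphi-\varphi\cdot\nabla\varphi,r)|\le\tfrac18\|\nabla r\|^2+\eta \tag{4.1}$$
whenever $\varphi\in\mathcal K$, $r\in V$, $\|r\|\le C_0\Theta$, and $\|\Pi r\|\le\eta'$.

Otherwise, let $E$ increase to a dense subspace and let $\eta'\to0$. The resulting counterexamples $r$ are bounded in $V$ and tend weakly to zero. They therefore tend to zero in $L^2_{loc}$, and the left side of (4.1) tends to zero, a contradiction.

Choose $R$ so that $E$ is supported in $|x|<R$. Then $\Pi_d=\Pi+T_d\Pi T_{-d}$ is an orthogonal projection.

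*Step 2: an ideal move.* Let $t_0$ be small, with $t_1/t_0$ an integer, and let $J(w)=w-\Pi w+\Lambda(w)$. Let $\bar v$ evolve from $w$ without force, except that at the times $t_0,2t_0,\dots,t_1$ we apply $J$ and $T_dJT_{-d}$.

For $t\ge t_0$, let $\Phi=\Phi^0+T_d\Phi^1$ be the field inserted most recently, and let $r=\bar v-\Phi$. Each later insertion replaces $r$ by $(I-\Pi_d)r$. The weak form of the NSE shows that $\Pi_d\bar v$ changes by $O(t_0)$ between insertions, as long as $\|r\|\le6\Theta$. So for small $t_0$ we have $\|\Pi_dr\|\le\eta'$, and (4.1) for both registers gives
$$(\|r\|^2)'+\tfrac32\|\nabla r\|^2\le4\eta .$$
Since $\|r(t_0)\|\le5\Theta$, this persists up to $t_1$. Hence
$$\|r(t)\|^2\le e^{-(t-t_0)}\|r(t_0)\|^2+4\eta,\qquad \int_{t_0}^{t_1}\|\nabla r\|^2\le\|r(t_0)\|^2+4\eta t_1 . \tag{4.2}$$
Moreover, once a register holds $\lambda\varphi_s$ with $\lambda\ge1/2$, it holds $\varphi_s$ after every later insertion.

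At the end we apply one more feedback map. For a step, it adds $(T_{d\pm1}-T_d)\Lambda(T_{-d}\bar v)$. For an exchange, it adds
$$\sum_{s,s'}\lambda_s(\bar v)\,\lambda_{s'}(T_{-d}\bar v)\,\big(\Psi(s,s')-\Phi_d(s,s')\big).$$
If the registers hold $s$ and $s'$, this map is locally a translation, and its output is $\Psi(s,s')+r(t_1)$. By (4.2), $\|r\|\le\delta/8$ during the last unit of time. The ideal trajectory from $0$ is $0$. This proves the ideal version of (b), with room to spare.

In case (a), set $r=\bar v-\Phi_d(s,s')$ on $[0,t_0]$ as well. There
$$(\|r\|^2)'+2\|\nabla r\|^2\le C_\varphi(\|r\|^2+\|r\|),$$
so $\|r\|\le6\delta$ for small $t_0$. Every insertion therefore restores $s$ and $s'$. By (4.2), $\|r\|\le6.5\delta$ throughout, and $\int_0^{t_1}\|\nabla r\|^2\le1$.

Let $\zeta$ be a tangent vector with $\|\zeta(0)\|\le1$. For small $t_0$, the energy estimate bounds $\|\zeta(t_0)\|$ by an absolute constant. Insertions act on $\zeta$ as $I-\Pi_d$, and $\Pi_d\zeta=O(t_0)$ between them. So (4.1) gives
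$$(\|\zeta\|^2)'+\|\zeta\|^2\le4\eta+C\|\nabla r\|^2\|\zeta\|^2 .$$
Thus $\|\zeta(t)\|^2\le C(e^{-t}+\eta)$ with $C$ absolute, which also fixes $C_0$. Our choice of $t_1$ and $\eta$ makes $\|\zeta(t_1)\|\le10^{-4}$.

*Step 3: pulses.* Each feedback map above comes from a fixed finite list, up to conjugation by $T_d$. Replace these maps, one at a time, by pulses from Proposition 3.4.

Consider the states and tangent vectors that enter a given pulse, for all $\|w\|\le5\Theta$, all $\|\zeta(0)\|\le1$, and all $d$. Together with their translates, they form a bounded subset of $V\times V$. So one pulse serves all $d$.

The lifts of the ideal operations are uniformly continuous on bounded sets, uniformly in $d$. Hence the true and ideal trajectories, with their derivatives, can be made arbitrarily close between pulses and at the end. The pulses take arbitrarily little time, and by (3.1) they contribute arbitrarily little to $\int\|v-v^0\|^2$. In (b) we set $\Phi^0=\Phi^1=0$ during the pulses. ∎

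### 4.2. Channels of arbitrary length

Let $D$ be a large multiple of 16. Place a *stationary* register at each point $jD$ and a *traveling* register at $jD+2R$. In one time period $P$, each traveler

1. steps to $(j+1)D-2R$ and performs $\gamma_-$ with the stationary register there;
2. steps back to $jD+2R$ and performs $\gamma_+$.

In each move, pair the traveler with the nearer stationary register, breaking ties to the left. Then $|d|\le D/2$. The force during this move is
$$f=\sum_jT_{jD}(f^0+T_df^1).$$
This defines a smooth force that is $D$-periodic in $x$ and $P$-periodic in $t$.

During a move, let $c_j=jD+\lfloor d/2\rfloor$ and $W_j=\{|x-c_j|<D/2\}$. Define the background field $U$ to equal $T_{jD}v^0$ on $W_j$. It has the same periods as $f$.

Let $M_0\ge1$ bound $\|v(t_*)\|_{H^1}$ and $\|\partial v(t_*)/\partial w\|_{\mathcal H\to H^1}$ for all moves and all $\|w\|\le5\Theta$. Put $M=\Theta+2M_0+1$. Between moves, we call a flow *digital* if
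$$\|u-\Phi\|_D\le\delta,\qquad \|u\|_{1,D}\le M,$$
where the *pattern field* $\Phi$ has one pattern in each register. During a move, $\Phi(t)$ denotes the pattern field at its start.

**Lemma 4.2.** *For large $D$, the following hold for $nD$-periodic flows, with constants independent of $n$.*

*(a) A digital flow stays digital, and its symbols follow the moves. It satisfies $[\![u-U-\Phi]\!]\le16\delta$ and $\|u(t)\|_{H^1(Q_j)}\le C$.*

*(b) Suppose $\|u(0)\|_{1,D}\le\Theta$ and $u$ is not digital after the first move. Then, for some register, $u-U$ is within $2\delta$ of the translate of a $\frac12\mathcal K$-valued function. The distance is measured in $L^2$ over the last unit of time of the move and over the $2R$ cells of that register.*

*(c) Let two digital flows have the same symbols in $|x-x_0|\le(\ell+4)D$ during $k$ consecutive moves. Throughout the following time interval of length $P$,*
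$$\|u-u'\|_{L^2(|x-x_0|<D)}\le C(2^{-k}+2^{-\ell}).$$
*The term $2^{-k}$ can be omitted if $u=u'$ on $|x-x_0|\le(\ell+4)D$ before these moves.*

*Proof.* Consider a move that starts with $\|u\|_{1,D}\le M$. Take a cutoff $\chi_j(x)$ that equals 1 for $|x-c_j|\le5D/8$, vanishes one unit further out, and satisfies $|\chi_j'|\le2$. Its support is covered by two windows, so
$$\|\nabla^\perp(\chi_j\psi)\|\le5\|\nabla^\perp\psi\|_D . \tag{4.3}$$

Let $\psi$ be the stream function of $u$. Let $v_j$ be the finite energy solution that starts from $\nabla^\perp(\chi_j\psi)$ and is driven by the force of pair $j$ alone. It is bounded in $H^1$ by some $M_1\ge M$ that does not depend on $D$.

For large $D$, the flows $u$ and $v_j$ have the same initial data and force on $|x-c_j|\le5D/8$. As long as $\|u\|_{H^1(Q_i)}\le M_1+1$ for all $i$, Lemma 2.1 gives
$$\|u-v_j\|_{H^1(Q_i)}\le Ce^{-\kappa D/16}\qquad\text{for }|i-c_j|\le9D/16, \tag{4.4}$$
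with $C$ independent of $D$. The $W_j$ cover the channel, so (4.4) improves the assumed bound. By continuity it holds for the whole move. In particular, $\|u-v_j\|_{H^1(W_j)}\le\delta/4$.

By (4.3), Lemma 4.1(a) applies to every $v_j$ in case (a), and Lemma 4.1(b) applies in case (b). A window meets at most two $W_j$, and a unit time interval meets at most two moves. This proves (a) and (b).

For (c), let $w=u-u'$ and $\theta=10^{-3}/M_0$. Define
$$\mathcal N=\sup_{i\in\mathbb Z}\,2^{-|i-x_0|/D}\big(\|w\|_{L^2(i<x<i+D)}+\theta\|w\|_{H^1(i<x<i+D)}\big).$$
We claim that each of the $k$ moves gives
$$\mathcal N_{\rm new}\le\max\{\mathcal N/2,\ C2^{-\ell}\}. \tag{4.5}$$
Windows with $|i-x_0|>\ell D$ contribute at most $C2^{-\ell}$. Fix any other window and a $W_j$ that meets it. Put $\omega=2^{|i-x_0|/D}\mathcal N$ and $\tilde w=v_j-v_j'$.

As in (4.3), at the start of the move $\|\tilde w\|\le15\omega$ and $\|\tilde w\|_{H^1}\le C\omega/\theta$. Both $v_j$ and $v_j'$ start in the same ball of Lemma 4.1(a). So at the end of the move $\|\tilde w\|+\theta\|\tilde w\|_{H^1}\le0.03\,\omega$.

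The remainder $z=w-\tilde w$ satisfies the equation of Lemma 2.1 with $a=u$, $a'=u'$, and
$$h=-(u-v_j)\cdot\nabla\tilde w-\tilde w\cdot\nabla(u'-v_j').$$
Initially it vanishes for $|x-c_j|\le5D/8$. On each cell,
$$\|h\|\le C\big(\|u-v_j\|_{H^1}+\|u'-v_j'\|_{H^1}\big)\|\tilde w\|_{H^2},$$
and Lemma 2.1 with $\rho=1$ gives $\|\tilde w\|_{L^2_tH^2}\le C\omega/\theta$.

Center $\rho$ in $W_j$. On each cell, either (4.4) applies or $\rho\le Ce^{-\kappa D/16}$. Hence both $\|\rho z(0)\|_{H^1}$ and $\|\rho h\|_{L^2_tL^2}$ are at most $Ce^{-\kappa D/16}\omega/\theta$, and
$$\|z\|_{H^1(W_j)}\le C\sqrt D\,e^{-\kappa D/16}\omega/\theta .$$
Adding the contributions of the two $W_j$ proves (4.5) for large $D$.

Iterate (4.5), and then apply Lemma 2.1 to $w$ over a time interval of length $P$. If $u=u'$ initially on the stated region, then $\mathcal N\le C2^{-\ell}$ from the start. ∎

## 5. Complexity Analysis

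We first construct a partly visible automaton. Consider a Boolean circuit with input $\mathbf z\in\{0,1\}^k$, a string of outputs $\mathsf C(\mathbf z)$, and one further output bit $\mathsf b(\mathbf z)$. In the next lemma, "computable" means computable in polynomial time, given the circuit.

**Lemma 5.1.** *There are a finite alphabet $\Sigma'$, a rule $s_j\mapsto F(s_{j-1},s_j,s_{j+1})$, and a map $\operatorname{vis}$ on $\Sigma'$ with the following property. For every circuit there are computable, polynomially bounded integers $n,N$ and computable configurations $\mathbf s(\mathbf z)$ on $\mathbb Z/n\mathbb Z$ such that:*

1. *The visible history of $\mathbf s(\mathbf z)$, and the full history of the sites $|j|\le k$, are computable from $\mathsf C(\mathbf z)$.*
2. *Each bit of $\mathsf C(\mathbf z)$ is visible at site $0$ for $k$ steps before step $N$, at times independent of $\mathbf z$.*
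3. *From step $N$ on, the configuration is constant and is computable from $\mathsf C(\mathbf z)$ and $\mathsf b(\mathbf z)$. The two possible values of $\mathsf b$ give configurations that differ in at least $n/2$ sites.*
4. *Suppose an orbit has the same visible part as that of $\mathbf s(\mathbf z)$ at steps $1,\dots,N$. Then at step $N$ it agrees with the orbit of $\mathbf s(\mathbf z')$, for some $\mathbf z'$ with $\mathsf C(\mathbf z')=\mathsf C(\mathbf z)$.*

*Proof.* Use a Turing machine on a circular tape of length $n\ge4k+2$. The squares with $|j|>k$ form the work zone, where the head starts. The tape carries position markers and a description of the circuit.

Attach a hidden bit to each square. Give the head a hidden accumulator bit and a visible flag. In one step, the machine may also apply a Boolean operation to the accumulator and the scanned hidden bit, or copy the accumulator to the flag. Its ordinary transitions never depend on hidden bits or on the flag.

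In $\mathbf s(\mathbf z)$, the input occupies $k$ hidden bits of the work zone, and all other hidden bits are zero. The machine does the following in polynomial time.

- It idles for one step, and then sets the accumulator and all non-input hidden bits to zero.
- It evaluates the gates, storing their values in hidden bits of the work zone.
- For each bit of $\mathsf C(\mathbf z)$, it copies the bit to the flag, clears the accumulator, walks to square 0, waits $k$ steps, and returns.
- It overwrites every hidden bit of the work zone with $\mathsf b(\mathbf z)$, clears the accumulator, and halts.

Writing the state of the head into the scanned square gives the rule $F$. The map $\operatorname{vis}$ deletes the hidden bits. Properties 1–3 hold by construction. For property 4, let $\mathbf z'$ be the input bits of the given orbit at step 1. The other hidden bits are erased, and the flags show that $\mathsf C(\mathbf z')=\mathsf C(\mathbf z)$. ∎

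We can now state the main result.

**Theorem 5.2.** *Let $I_H$ be any observation operator as in Section 2.1, and let $0<\varepsilon<1/4$ and $K>0$. For every sufficiently large $\Theta$, there is a smooth force $f$, periodic in $x$ and $t$ and independent of $n$, with the following property.*

*Suppose a randomized polynomial time algorithm, given $n$ and any determining record on $[0,T]$, returns with probability at least $2/3$ a field $v$ such that*
$$\|v-u(T)\|_{\rm rms}\le K$$
*for some compatible flow $u$. Then NP = RP.*

**Remark 5.3.** The flows that generate the hard records are digital. By Lemma 4.2(a), they satisfy $|b(e,u,e)|\le C\|e\|\|\nabla e\|$ on the periodic channel, with $C$ independent of $n$. The energy argument of [3] therefore applies with $\mu$ and a mesh size $H'$ independent of $n$. On that mesh, nudging converges exponentially in $\|\cdot\|_{\rm rms}$, down to a constant multiple of the noise.

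**Remark 5.4.** An accurate ROM basis does not remove the difficulty. At multiples of $P$, these flows lie within $\delta$ of a known linear space of dimension $2n|\Sigma|$. Also, the set of admissible initial states is convex, so for a linear model the compatible states would form a convex set. The hardness comes from the nonlinearity of the NSE.

*Proof of Theorem 5.2.* *Step 1: the force.* Let $\Sigma=\Sigma'\cup(\Sigma')^2$, and let $\operatorname{vis}$ act on pairs componentwise. With the stationary symbol listed first, set
$$\gamma_-(b,a)=((a,b),b),\qquad \gamma_+((a,b),c)=(F(a,b,c),F(a,b,c)),$$
and extend these maps arbitrarily. If both registers of site $j$ hold $s_j$ for every $j$, then one period performs one step of $F$.

Choose $g\in\mathcal V$ with $\|I_Hg\|=1$. Assign to the visible symbols integer translates $g_{\operatorname{vis}s}$ of $g$ that occupy disjoint sets of cells. Since $I_H$ has finite rank on each cell, there are $k_s\in\mathcal V$ with $I_Hk_s=0$ and $\|k_s\|=2K+2$, supported in further distinct cells. Let
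$$\varphi_s=g_{\operatorname{vis}s}+k_s .$$
Then $I_H\varphi_s$ is a unit vector that depends only on $\operatorname{vis}s$, and different visible symbols give orthogonal vectors. Choose $\delta$ with $16C_I\delta\le\varepsilon/2$, and take the force of Section 4.2.

*Step 2: the record.* Let $\mathsf C$ be a formula with exactly one satisfying assignment $\mathbf z$, and let $\mathsf b(\mathbf z)=z_i$. Let $T=(N+N_0)P$, where the constant $N_0$ is chosen below. Let $u^*$ start from the pattern field of $\mathbf s(\mathbf z)$, and let $\Phi(t)$ be its pattern field at later times.

By Lemma 5.1(1), the visible history is computable without knowing $\mathbf z$, because $\mathsf C(\mathbf z)=1$. On each space-time period, $I_H(U+\Phi)$ is one of finitely many $L^2$ functions, selected by the nearby visible symbols. Approximate each of them, once and for all, by a rational step function with error at most $\varepsilon/4$. From this fixed table we assemble in polynomial time a record $Y$ with
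$$[\![Y-I_H(U+\Phi)]\!]\le\varepsilon/2 .$$
A window meets at most three registers, so $\|u^*(0)\|_{1,D}\le\Theta$. By Lemma 4.2(a), $u^*$ is compatible with $Y$.

*Step 3: the record is determining.* Every compatible flow $u$ satisfies
$$[\![I_H(u-U-\Phi)]\!]\le3\varepsilon/2. \tag{5.1}$$
Suppose $u$ is not digital after the first move. On the register given by Lemma 4.2(b), $I_H\Phi$ has norm 1, whereas $I_H$ maps $\frac12\mathcal K$ into the ball of radius $1/2$. Hence
$$\tfrac12\le\tfrac32\varepsilon+2C_I\delta\le2\varepsilon,$$
a contradiction. So $u$ is digital after the first move, and remains so.

Its visible symbols then agree with those of $u^*$ up to time $T$. Otherwise, (5.1) and Lemma 4.2(a) would give $\sqrt2\le2\varepsilon$. In particular, from time $P$ on its symbols form an orbit of $F$.

By Lemma 5.1(4) and the uniqueness of $\mathbf z$, all compatible flows have the same symbols from time $NP$ on. Lemma 4.2(c), with $\ell\to\infty$, gives (2.3) once $N_0$ is large enough.

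*Step 4: the reduction.* By Lemma 5.1(3), we can compute the two possible final pattern fields, for $z_i=0$ and $z_i=1$. They differ in at least $n$ registers, so they are at least $2K+2$ apart in $\|\cdot\|_{\rm rms}$. A successful output $v$ is within $K+\delta$ of the correct one, and so reveals $z_i$.

Repeating this for every $i$, with majority votes, finds $\mathbf z$ in randomized polynomial time. Lemma 2.2 completes the proof. ∎

Theorem 5.2 concerns worst case records and bounded noise. We turn to typical records and random noise.

Keep the same force, and keep only the sensors in $|x|<R$. They report
$$\mathcal Y(t)=\int_0^tI_Hu\big|_{|x|<R}\,dt'+\sigma W(t),\qquad 0\le t\le T,$$
where $W$ is a standard Brownian motion in their finite-dimensional range. An *efficient filter* is a polynomial size family of randomized circuits that reads polynomially many digits of $\mathcal Y$ at polynomially many prescribed times.

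**Theorem 5.5.** *Suppose there are one-way permutations secure against circuits of polynomial size. For even $k$, there are $n$ and $T$, polynomial in $k$, and an efficiently samplable distribution of initial states, such that the following hold for every $\sigma>0$.*

*(a) Some estimator based on $\mathcal Y$ equals $u(T)$ with probability at least $1-Ce^{-ck}$, where $C,c>0$ are independent of $k$.*

*(b) No efficient filter achieves $\|v-u(T)\|_{\rm rms}\le K$ with probability at least $2/3$ for infinitely many $k$.*

**Remark 5.6.** The noise level $\sigma$ is chosen after the force, and may be arbitrarily small. The flows are uniformly bounded, so (a) implies that the posterior mean has exponentially small mean square error.

*Proof of Theorem 5.5.* Take $\mathsf C$ and $\mathsf b$ from Lemma 2.3. Let $u(0)$ be the pattern field of $\mathbf s(\mathbf z)$, with $\mathbf z$ uniformly random, and let $T=NP$.

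(a) Consider the increment of $\mathcal Y-\int I_HU$ over the first unit of time of a period. Its mean is within $16C_I\delta<1/8$ of $I_H\varphi_s$, where $s$ is the symbol at site 0. The possible values of $I_H\varphi_s$ are $\sqrt2$ apart.

By Lemma 5.1(2), averaging $k$ such increments identifies each bit of $\mathsf C(\mathbf z)$, with exponentially small probability of error. Since $\mathsf C$ is a permutation, this determines $\mathbf z$, and hence $u$.

(b) We show that $\mathcal Y$ can be simulated from $\mathsf C(\mathbf z)$ alone. Choose $\ell=O(\log k)$ so that $2^{-\ell}\sqrt T\to0$. For each period $m$, consider the word formed by the symbols at the sites $|j|\le2\ell+6$ at step $\max\{m-\ell,0\}$.

Two of our flows with the same word have the same symbols in $|x|\le(\ell+4)D$ from that step until step $m$. If $m<\ell$, they also have the same initial data there. By Lemma 4.2(c), their noiseless sensor signals differ by at most $C2^{-\ell}$ during period $m$.

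There are at most $N|\Sigma'|^{4\ell+13}$ pairs of a period and a word, which is polynomial in $k$. For each pair that occurs, choose one flow and store, to high precision, the integrals of its signal between the sampling times. This table has polynomial size and can be built into a circuit.

For large $k$ we have $2\ell+6\le k$, so by Lemma 5.1(1) the words are computable from $\mathsf C(\mathbf z)$. The table then supplies a signal within $C2^{-\ell}\sqrt T$ of the true one in $L^2(0,T)$. Add independent Gaussian noise to it. By Pinsker's inequality, the simulated and true observations differ in total variation by at most $C2^{-\ell}\sqrt T/\sigma+o(1)$, which tends to zero.

Run the filter on the simulated observations. If (b) failed, then Step 4 of the previous proof would recover $\mathsf b(\mathbf z)$ with probability at least $2/3-o(1)$ for infinitely many $k$. This contradicts Lemma 2.3. ∎

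## 6. Conclusions

For the 2D NSE, observations can determine a flow without making it efficiently recoverable. Under standard complexity assumptions, we proved this at fixed viscosity and forcing, both for worst case records with small bounded noise and for typical records with Gaussian noise. The conclusion applies to every efficient method, including adaptive nudging, ensemble filters, and reduced order or learned models. A general guarantee of efficient recovery must therefore assume more than identifiability, and a resolution condition such as (1.1) is one such assumption.

Our force is specially constructed and time-periodic, and we have not estimated its size. The results do not say that any particular engineering flow is hard to assimilate.

Three questions remain. The first is whether hardness persists for steady forces. The second is whether Theorem 5.5 holds with sensors throughout the channel, where averaging in time could expose the hidden bits. The third is which additional properties of a flow make recovery efficient on meshes much coarser than (1.1) allows.
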